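\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Th}{\mathcal{T}_h}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\begin{document}
\title[Scott--Vogelius elements in three dimensions]{The Scott--Vogelius elements in three dimensions: the minimal degree is five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For velocity degree $k\ge5$ we identify the Scott--Vogelius pressure space on shape-regular tetrahedral meshes and show that the inf-sup constant is equivalent to a quantity computed at single edges and vertices. This equivalence is false for $k=4$: the constant can decay exponentially on meshes with finitely many local shapes.
\end{abstract}

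\section{Introduction}

The Scott--Vogelius method pairs continuous piecewise polynomial velocities of degree $k$ with their divergences, so it conserves mass exactly. In two dimensions, Scott and Vogelius \cite{SV} described the pressure space by conditions at singular vertices and proved stability for $k\ge4$. Guzm\'an and Scott \cite{GS} showed that on every shape-regular mesh the inf-sup constant is bounded below by a local measure of the distance from singularity. They regarded a general result in three dimensions as out of reach. Christiansen and Hu \cite{CH} list the description of the singular edges and vertices, and the minimal degree, as open problems.

The unconditional results that we know in three dimensions concern special meshes. Apart from split meshes (see, for example, \cite{GN}), they treat the Freudenthal mesh of a cube. There Zhang \cite{Z} proved stability for $k\ge6$. Farrell, Mitchell and Scott \cite{FMS} conjectured that $k\ge4$ suffices, and this was recently proved in \cite{DMYZ,LL}; further proofs are cited in \cite{DMYZ}. On more general meshes, Neilan \cite{N} obtained stability for $k\ge6$ under a condition that he states as a conjecture.

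In this paper we prove the three-dimensional theorem and find its minimal degree. Theorem \ref{main} covers every $k\ge5$ and every shape-regular mesh that resolves the corners of the domain, as all sufficiently fine meshes do. The pressure space is cut out by an alternating sum on each singular edge and by conditions on the values and gradients at each vertex. The inf-sup constant is bounded above and below by multiples of one local quantity, which does not depend on $k$. In particular, the method is stable on the uniform refinements of an arbitrary tetrahedral mesh. Theorem \ref{quartic} shows that the result fails for $k=4$, on a square pyramid. So the threshold of the planar theory and of the Freudenthal mesh does not carry over to general meshes.

The outline of the stability proof comes from \cite{GS,Z}. Given a pressure, one matches its element averages, then its data at vertices, then its traces on edges, and finally uses element bubbles. The vertex and edge steps disturb the averages, which must be restored without changing the divergence on any edge. For $k\ge6$ the square of the cubic face bubble does this. For $k=5$ there is no such field on two tetrahedra in general, and the Freudenthal proofs use the particular geometry of that mesh.

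Our main task is therefore to restore the averages with quintics, at a cost that depends on the mesh only through its shape regularity. By duality, we must show that a piecewise constant attached to an approximate spurious mode has small jumps. We first compare the two ends of an edge to exclude jumps around edges that lie in four tetrahedra. The Gauss--Bonnet formula on the link of a vertex then excludes all remaining jumps. The alternating relations around an edge are dual to those used for planar cubics in \cite{GS3}, and degenerate faces play the role of the degenerate edges of \cite{APS}. The separation of edge traces into end and middle parts, and a vertex matrix for pressure values, appear for the Freudenthal mesh in \cite{DMYZ,LL}.

Our constants depend on $k$. The vertex conditions are given by explicit matrices, and we do not classify the stars for which these lose rank. The quartic examples are graded toward a corner; we do not know whether quasi-uniform examples exist.

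Section \ref{prelim} fixes the notation, Section \ref{proof} treats $k\ge5$, and Section \ref{fail} treats $k=4$.

\section{Preliminaries}\label{prelim}

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz polyhedron. Near a boundary point, $\Omega$ is a half-space, or a wedge along a \emph{ridge}, except at finitely many \emph{corners}. Let $\Th$ belong to a shape-regular family of conforming tetrahedral meshes of $\Omega$. Constants $C$ depend only on $\Omega$, $k$ and the shape regularity. We write $h_e,h_F$ for diameters, $h$ for the local mesh size, and $\|\cdot\|$ for the $L^2(\Omega)$ norm. An edge or face is \emph{interior} if it is not contained in $\partial\Omega$. The \emph{valence} of an edge is the number of tetrahedra containing it.

\begin{Def}\label{corners}
The mesh \emph{resolves the corners} if
\begin{enumerate}
\item[(i)] no interior face has three corners as its vertices;
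\item[(ii)] whenever an interior edge joins a corner to a vertex $z$, the vertex $z$ lies in $\Omega$ and is joined to no other corner.
\end{enumerate}
\end{Def}

Since $\Omega$ is a cone near each corner, this holds for all meshes of maximal size at most some $h_0(\Omega)$. We set
\[
V_h^k=\{v\in [H^1_0(\Omega)]^3:\ v|_T\in[P^k(T)]^3\ \ \forall\, T\in\Th\},
\qquad
\beta_h^k=\inf_{0\ne q\in\dive V_h^k}\ \sup_{0\neq v\in V_h^k}\frac{\int_\Omega q\dive v}{\|q\|\,\|\nabla v\|}.
\]
Equivalently, $1/\beta_h^k$ is the least constant $M$ such that each $q\in\dive V_h^k$ has a preimage with $\|\nabla v\|\le M\|q\|$.

Let $\lambda_z$ be the piecewise linear nodal function of the vertex $z$, and $\lambda_z^T$ its restriction to $T$. Suppose that $T,T'$ share the face $F$, which is spanned by an edge $e$ and a vertex $r$. Let $\theta,\theta'$ be their dihedral angles at $e$, let $d$ be the distance from $r$ to the line of $e$, and let $n_T$ be the unit normal of $F$ pointing out of $T$. Then
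\begin{equation}\label{kappa}
\nabla\lambda_r^T-\nabla\lambda_r^{T'}=\kappa_{F,e}\,n_T,\qquad
\kappa_{F,e}=\frac{\cot\theta+\cot\theta'}{d}=\frac{\sin(\theta+\theta')}{d\sin\theta\sin\theta'} .
\end{equation}

Let $\Theta(e)$ be the maximum of $|\sin(\theta+\theta')|$ over the interior faces through $e$, or zero if there are none. We call $e$ \emph{singular} if $\Theta(e)=0$. Summing the angles shows that $\Theta(e)\ge1/C$ for interior edges of valence other than four. Number the tetrahedra around $e$ consecutively as $T_1,\dots,T_n$. For numbers or functions $g_i$ attached to them, put
\[
A_e(g)=\sum_{i=1}^n(-1)^ig_i,
\]
except that $A_e=0$ if $e$ is interior and $n$ is odd. The following lemma is proved in the appendix.

\begin{lemma}\label{edge}
{\rm(a)} If $v$ is continuous and piecewise polynomial near $e$ and vanishes on the boundary faces through $e$, then on $e$
\[
|A_e(\dive v)|\le C\,\Theta(e)\max_i\|\nabla v\|_{L^\infty(T_i)} .
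\]
{\rm(b)} Let $g\in\mathbb R^n$, with $A_e(g)=0$ if $e$ is singular. There are vectors $u_r$, one for each interior face spanned by $e$ and a vertex $r$, such that
\[
\sum_{r}u_r\cdot\nabla\lambda_r^{T_i}=g_i\quad(1\le i\le n),\qquad
|u_r|\le Ch_e\Big(\max_i|g_i|+\frac{|A_e(g)|}{\Theta(e)}\Big).
\]
The last quotient is omitted if $e$ is singular.
\end{lemma}

Let $\omega_z$ be the union of the tetrahedra containing the vertex $z$. For $m=1,2$, let $H_z^m$ consist of the continuous vector fields on $\omega_z$ that are homogeneous polynomials of degree $m$ about $z$ on each tetrahedron and vanish on the boundary faces through $z$. Let $\sigma(z)$ be the largest $\sigma\le1$ such that, for $m=1,2$, every $g\in\dive H_z^m$ has a preimage $u\in H_z^m$ with
\[
\sigma\|\nabla u\|_{L^2(\omega_z)}\le\|g\|_{L^2(\omega_z)} .
\]
Thus $\sigma(z)>0$ is given by the smallest nonzero singular values of two matrices of bounded size, and it depends only on the shape of the star. The local quantity of this paper is
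\[
\sigma_h=\min\Big\{\min_z\sigma(z),\ \min_{e\text{ nonsingular}}\Theta(e)\Big\}.
\]

\begin{Def}
The space $Q_h^{k-1}$ consists of the discontinuous piecewise polynomials $q$ of degree at most $k-1$, with $\int_\Omega q=0$, such that
\begin{enumerate}
\item[(i)] $A_e(q)=0$ on every singular edge $e$;
\item[(ii)] at every vertex $z$ and for $m=1,2$, the piecewise Taylor term of $q$ of degree $m-1$ belongs to $\dive H_z^m$.
\end{enumerate}
\end{Def}

The Taylor term of degree $m$ at $z$ of a field in $V_h^k$ lies in $H_z^m$. Together with Lemma \ref{edge}(a), this gives $\dive V_h^k\subset Q_h^{k-1}$.

We use Bernstein polynomials $B_\nu=\frac{|\nu|!}{\nu!}\lambda^\nu$ and write multi-indices as monomials in the vertices. For example, $\nu=z^2y^2r$ has degree five, is supported on the face $zyr$, and has $\nu/r=z^2y^2$. We call $\nu$ \emph{interior} if the simplex spanned by its support is not contained in $\partial\Omega$. The fields in $V_h^k$ are the sums $v=\sum v_\nu B_\nu$ over the interior indices of degree $k$, and
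\begin{equation}\label{divB}
\dive(v_\nu B_\nu)=k\sum_{i\in\operatorname{supp}\nu}(v_\nu\cdot\nabla\lambda_i)\,B_{\nu/i}.
\end{equation}
We write $q|_T=\sum_{|\alpha|=k-1}q_{T,\alpha}B_\alpha$ for pressures. An \emph{edge index} is one supported on at most two vertices. Thus $q|_T$ vanishes on all edges of $T$ exactly when its coefficients at the edge indices vanish. All $B_\alpha$ of a given degree have the same integral over $T$.

\section{Establishing the inf-sup condition for $k\ge5$}\label{proof}

\subsection{Preliminary stability results}

The first result is the stability of the Bernardi--Raugel element \cite{BR}.

\begin{proposition}\label{means}
For every $q\in L^2(\Omega)$ with $\int_\Omega q=0$ there is $v\in V_h^3$ such that $\int_T\dive v=\int_Tq$ for all $T\in\Th$ and $\|\nabla v\|\le C\|q\|$.
\end{proposition}

The second is also known \cite{Z,N}. We include its short proof.

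\begin{proposition}\label{bubble}
Let $k\ge4$. If $q\in P^{k-1}(T)$ vanishes on the edges of $T$ and has mean zero, then $q=\dive v$ for some $v\in[P^k(T)]^3$ with $v=0$ on $\partial T$ and $\|\nabla v\|_{L^2(T)}\le C\|q\|_{L^2(T)}$.
\end{proposition}

\begin{proof}
Suppose that $q\mapsto\sum p_\alpha q_\alpha$ annihilates the divergences of all such $v$. By \eqref{divB}, $\sum_ip_{\nu/i}\nabla\lambda_i=0$ for each $\nu$ of full support, so the four numbers $p_{\nu/i}$ are equal. Any two such $\nu$ are linked by a chain of such indices in which neighbors have a quotient in common. Every $\alpha$ that is not an edge index is one of these quotients. Hence $p$ is constant off the edge indices, and the functional vanishes on the given $q$. The bound follows by a Piola map to a reference tetrahedron.
\end{proof}

\subsection{Pressure functionals}

Take numbers $c_T$ and $x_{T,\alpha}$, with $x_{T,\alpha}=0$ unless $\alpha$ is an edge index, and define
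\begin{equation}\label{L}
L(q)=\frac1k\sum_{T}\sum_\alpha\big(|T|c_T+x_{T,\alpha}\big)\,q_{T,\alpha}.
\end{equation}
By Proposition \ref{bubble}, every functional that annihilates $\dive V_h^k$, $k\ge4$, has this form. For an interior face $F=T\cap T'$ put
\[
\delta_F=|c_T-c_{T'}|,\qquad j_{T,F}=\tfrac13|F|(c_{T'}-c_T),\qquad J_F=-j_{T,F}\,n_T .
\]
The vector $J_F$ does not depend on the order of $T$ and $T'$. We have $\sum_i\nabla\lambda_i^T=0$, and $|T|\nabla\lambda^T_i=-\frac13|F|n_T$ for the face $F$ opposite $i$. So \eqref{divB} gives $L(\dive v)=\sum_\nu R_\nu\cdot v_\nu$, where
\begin{equation}\label{R}
R_\nu=\sum_{T\supset\operatorname{supp}\nu}\ \sum_{i\in\operatorname{supp}\nu}x_{T,\nu/i}\nabla\lambda_i^T+\sum_{F\supset\operatorname{supp}\nu}J_F .
\end{equation}

\subsection{Controlling the jumps with quintics}\label{jumps}

In this subsection $k=5$ and the mesh resolves the corners. For each interior face $F$, choose a vertex $z_F$ of $F$ that is not a corner. Let $\mathcal N_F$ be the set of vertices at most two edges away from $z_F$.

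\begin{proposition}\label{key}
For every $\eta>0$ there is a constant $C_\eta$ such that, for all $c$, $x$ and $F$,
\[
\delta_F\le C_\eta h_F^{-2}\max_\nu|R_\nu|+\eta\max_G\delta_G .
\]
The maxima are over the interior indices $\nu$ and interior faces $G$ that have a vertex in $\mathcal N_F$. Apart from $\eta$, the constant depends only on $\Omega$ and the shape regularity.
\end{proposition}

The proof is by contradiction and occupies the rest of this subsection. If the claim fails, then after scaling there is a sequence of meshes, faces and data with
\[
h_F=1,\qquad \max_G\delta_G=1,\qquad \delta_F\ge\eta,\qquad \max_\nu|R_\nu|\to0 .
\]
Put $z_0=z_F$ and $\mathcal N=\mathcal N_F$. Pass to a subsequence along which the tetrahedra meeting $\mathcal N$ have fixed incidence relations, boundary faces and corners, and the dihedral angles of $\Omega$ at their edges are fixed. We may assume that these tetrahedra converge to nondegenerate ones and that the jumps of $c$ converge. Geometric statements below refer to the limit mesh. The numbers $x_{T,\alpha}$ need not stay bounded.

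Write $m_{T,zy}=x_{T,z^2y^2}$ and $x_{T,zy}=x_{T,z^3y}$. Let $G=zyr=T\cap T'$ be an interior face. The components of $R_{z^2y^2r}$ and $R_{z^3yr}$ tangent to $G$ show that $m_{T,zy}+m_{T',zy}$ and $x_{T,zy}+x_{T',zy}$ tend to zero. After changing the data by $o(1)$, we may assume that both quantities alternate in sign exactly around each edge. In particular, they vanish on interior edges of odd valence. By \eqref{kappa}, the normal components give
\begin{align}
\kappa_{G,zy}\,m_{T,zy}&=j_{T,G}+o(1),\label{M}\\
\kappa_{G,zy}\,x_{T,zy}+\kappa_{G,zr}\,x_{T,zr}&=j_{T,G}+o(1).\label{F}
\end{align}

Call an interior face $G$ \emph{active} if $\lim\delta_G\neq0$, and \emph{degenerate at $e$} if $\lim\kappa_{G,e}=0$. The latter means that the two adjacent dihedral angles sum to $\pi$. Call an edge \emph{live} if it lies in an active face, and \emph{dead} otherwise. The face $F$ is active. We use three facts.

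\begin{enumerate}
\item[(F1)] Each interior face through a live edge $e$ is active or degenerate at $e$. A live interior edge has even valence.
\item[(F2)] A live boundary edge at which $\Omega$ has the angle $\pi$ has valence at least three, and all interior faces through it are active.
\item[(F3)] At an interior edge of valence at least six, at most two faces are degenerate, and if there are two they are consecutive.
\end{enumerate}

For (F1), note that $|m_{T,e}|$ is bounded away from zero by \eqref{M}. For (F2), valence two would give $\kappa_{G,e}=0$ along the whole sequence, and at higher valence no face is degenerate. For (F3), two nonconsecutive degenerate faces would give four distinct angles with sum $2\pi$.

On a live edge $zy$, the ratio $t_{zy}=x_{T,zy}/m_{T,zy}$ does not depend on $T$. We may assume that it has a limit $\bar t_{zy}\in\mathbb R\cup\{\infty\}$. For an active face $zyr$, equations \eqref{M} and \eqref{F} give
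\begin{equation}\label{t}
(1+o(1))\,t_{zy}+(1+o(1))\,t_{zr}=1+o(1).
\end{equation}
So $\bar t_{zy}$ and $\bar t_{zr}$ are both infinite, or are both finite with sum $1$.

\begin{lemma}\label{four}
Let $e=zy$ be a live interior edge of valence four.
\begin{enumerate}
\item[(a)] The numbers $\bar t_{zy}$ and $\bar t_{yz}$ are not both equal to $1/2$.
\item[(b)] Either all four faces through $e$ are active, or exactly two opposite faces $zyr$ and $zyr'$ are. In the second case we call $e$ \emph{straight}. The two active faces are then coplanar, and $\frac12(r+r')=z+\mu(y-z)$ for some $\mu\in\mathbb R$.
\item[(c)] Let $e$ be straight. If $\mu\ne0$, then $\bar t_{zy}=1-2/\mu$. If $\mu=0$, then $\bar t_{zy}=\infty$ and $\bar t_{yz}=-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the tetrahedra $T_i$ and their angles $\theta_i$ modulo four. Let $G_i=T_{i-1}\cap T_i$ have third vertex $r_i$, at distance $d_i$ from the line of $e$. With $j_i=j_{T_{i-1},G_i}$ and $\kappa_i=\kappa_{G_i,e}$, equation \eqref{M} reads $j_i=(-1)^im\kappa_i+o(1)$ for a common $m$. Since the angles sum to $2\pi$,
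\begin{equation}\label{opp}
\kappa_{i+2}=-\frac{d_i}{d_{i+2}}\,\frac{\sin\theta_{i-1}\sin\theta_i}{\sin\theta_{i+1}\sin\theta_{i+2}}\;\kappa_i .
\end{equation}
Hence, in the limit, $j_i$ and $j_{i+2}$ both vanish or have opposite signs. This proves the alternative in (b).

Let $J=\lim\sum_iJ_{G_i}$. We claim that $J\ne0$. Up to a rotation about $e$, it equals $\sum j_i\tau_i$, where $\tau_i$ is the unit vector perpendicular to $e$ pointing into $G_i$. After renumbering, $j_1,j_2\ge0\ge j_3,j_4$ in the limit. Then $j_1\tau_1+j_2\tau_2$ lies in the sector of $T_1$, and $-j_3\tau_3-j_4\tau_4$ lies in the sector of $T_3$. These sectors meet only at $0$, so $J=0$ would make $e$ dead.

Put $M_y=\sum_{T\supset e}m_{T,e}\nabla\lambda_y^T$, and define $M_z$ likewise. Let $\ell$ be an affine function with $\ell(z)=0$ and $\ell(y)=1$. Around $e$ we have $\ell=\lambda_y+\sum\ell(r_i)\lambda_{r_i}$, and $\sum_Tm_{T,e}\nabla\ell=0$ by alternation. Using $R_{z^2y^2r_i}\to0$, and arguing in the same way with $1-\ell$, we get
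\begin{equation}\label{My}
M_y=\sum_i\ell(r_i)J_{G_i}+o(1),\qquad M_z=\sum_i(1-\ell(r_i))J_{G_i}+o(1).
\end{equation}
The residuals at $z^3y^2$ and $z^2y^3$ give
\begin{equation}\label{E}
M_z+t_{zy}M_y+J\to0,\qquad M_y+t_{yz}M_z+J\to0 .
\end{equation}
If both ratios tend to $1/2$, adding these gives $\frac72J=0$. This proves (a).

Now suppose that only $G_1$ and $G_3$ are active. By (F1), $\theta_1+\theta_2=\theta_3+\theta_4=\pi$ in the limit, so $G_1$ and $G_3$ are coplanar, and \eqref{opp} gives $j_3/j_1\to-d_1/d_3$. The jumps of $c$ across $G_2$ and $G_4$ tend to zero, so the definition of $j_i$ also gives $j_3/j_1\to-d_3/d_1$. Hence $d_1=d_3$, which proves (b), and both $J_{G_1}$ and $J_{G_3}$ tend to $J/2$. By \eqref{My}, $M_y\to\mu J$ and $M_z\to(1-\mu)J$. Part (c) now follows from \eqref{E}.
\end{proof}

Let $z\in\mathcal N$ not be a corner. Projecting the tetrahedra at $z$ onto the unit sphere about $z$ gives the \emph{link} of $z$. It is a geodesic triangulation of a region $\Sigma$, which is the sphere, a hemisphere, or a lune with two antipodal \emph{poles}. A node $y$ represents the edge $zy$, an arc $yr$ represents the face $zyr$, and the angles are dihedral angles. Nodes on $\partial\Sigma$ other than the poles are called \emph{flat}; (F2) applies to them. We transfer the words active, live, degenerate and straight to arcs and nodes.

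A straight node is \emph{special} if $\mu=0$, that is, if the far ends of its two active arcs are antipodal. We need one more fact.

\begin{enumerate}
\item[(F4)] If an inactive interior arc has two live ends, then the third nodes of its two triangles are antipodal.
\end{enumerate}

Indeed, by (F1) the arc is degenerate at both ends, so these two nodes lie on two distinct great circles.

\begin{lemma}\label{link}
Let $\Gamma$ be a component of the graph of active arcs in the link of $z$, and suppose that $\Gamma$ contains an interior node. Then one of the following holds:
\begin{enumerate}
\item[(a)] $\bar t_{zy}=1/2$ for all nodes $y$ of $\Gamma$;
\item[(b)] $\bar t_{zy}=\infty$ for all nodes $y$ of $\Gamma$, and $\Gamma$ contains a special node. If $z\in\Omega$, it contains at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Gamma$ contains a triangle, the three equations \eqref{t} form a system whose limit is invertible, with solution $(\frac12,\frac12,\frac12)$. Then \eqref{t} gives (a). Assume from now on that $\Gamma$ contains no triangle.

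\emph{Step 1.} Let $y\in\Gamma$ be interior and not straight. By (F1), (F3) and Lemma \ref{four}, it has active arcs to four consecutive neighbors $y_1,\dots,y_4$. We claim that each of $y_2,y_3$ is a pole or is special.

Consider $y_2$. The arcs $y_2y_1$ and $y_2y_3$ are not active. If $y_2$ were flat, then by (F2) both would be boundary arcs. So $y_2$ would have valence two, contrary to (F2). If $y_2$ is interior, then by (F4) the triangles beyond these two arcs both have the antipode of $y$ as their third node. So $y_2$ has valence four and is special. The same argument applies to $y_3$. Being adjacent, $y_2$ and $y_3$ are not both poles.

\emph{Step 2.} Suppose that an active arc joins a straight node $y\in\Gamma$ to a flat node $b$. By (F2), $b$ has an active arc $by'$ next to $by$. The arc $yy'$ is interior and inactive. By (F4), the neighbor of $y$ opposite to $b$ is antipodal to $b$. So $y$ is special.

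\emph{Step 3.} Suppose that $\Gamma$ has no special node. By Steps 1 and 2, its interior nodes are straight, and active arcs join them only to straight nodes or poles. They therefore lie on a closed great circle, or on a half circle from pole to pole. In the second case there are at least two straight nodes, since a single one would be special.

Place $z$ at the origin and list the corresponding mesh vertices in order. Lemma \ref{four} and \eqref{t} give
\[
y_{i-1}+y_{i+1}=2\mu_iy_i,\qquad \frac1{\mu_i}+\frac1{\mu_{i+1}}=\frac12,
\]
for straight nodes and for consecutive straight nodes, respectively. Here $\mu_i>0$ exactly when the two arcs at $y_i$ have total length less than $\pi$. This is always so on a half circle. On a closed circle, one negative $\mu_i$ would force the signs to alternate. That would give at least two disjoint pairs of arcs, each longer than $\pi$, which is impossible.

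So all $\mu_i$ are positive, and hence all exceed $2$. Choose a linear function that vanishes at the poles on this curve, if there are any, and is positive at some $y_i$. At a vertex where it is largest, the relation $y_{i-1}+y_{i+1}=2\mu_iy_i$ fails.

Thus $\Gamma$ has a special node, and $\bar t=\infty$ on $\Gamma$ by Lemma \ref{four}(c) and \eqref{t}. Finally, let $z\in\Omega$, so that all nodes are interior. If some node of $\Gamma$ is not straight, Step 1 gives two special nodes. Otherwise all nodes of $\Gamma$ are special, by Lemma \ref{four}(c).
\end{proof}

Let $z$ be $z_0$ or a neighbor of $z_0$, and not a corner. Then case (b) of Lemma \ref{link} cannot occur at $z$. Otherwise, by Definition \ref{corners}(ii), there would be a special node $y$ that is not a corner. Lemma \ref{four}(c) would give $\bar t_{yz}=-1$, contradicting Lemma \ref{link} at the vertex $y\in\mathcal N$.

It now follows from Lemma \ref{four}(a) that a live interior edge of valence four at $z_0$ must end at a corner. There is at most one such edge, and there is none unless $z_0\in\Omega$. We call its node in the link of $z_0$ \emph{exceptional}. Since $F$ is active, the next lemma completes the proof of Proposition \ref{key}.

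\begin{lemma}\label{GB}
The link of $z_0$ has no active arc.
\end{lemma}

\begin{proof}
Suppose that it has one. Let $K$ be the collection of triangles whose three nodes are live, and let $n_y$ be the number of these at the node $y$. We describe $K$ at each live node other than a pole.

At a nonexceptional interior node the valence is at least six. By (F1) and (F3), there are at most two dead neighbors; they are consecutive and lie across degenerate arcs. So either $K$ surrounds the node and $n_y\ge6$, or $K$ forms a single fan with $n_y\ge3$ and angle at most $\pi$.

At a flat node $b$, only the two neighbors along $\partial\Sigma$ can be dead. Call each dead one a \emph{free end} at $b$. By (F2), $K$ forms a single fan of angle at most $\pi$, and $3-n_b$ is at most the number of free ends at $b$. If a neighbor along $\partial\Sigma$ is live, the boundary arc to it lies in $K$.

In both cases every active arc at the node is a side of a triangle of $K$. Every active arc has an end of one of these two kinds, so $K$ is not empty. At an exceptional node it follows that either $K$ surrounds the node, with $n_y=4$, or the node is straight and $K$ forms a fan with $n_y=2$ and angle $\pi$.

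Glue the triangles of $K$ along their common arcs only, so that a pole may be split into several copies. The result is a compact surface that is locally convex away from the poles. Let $K_0$ be one of its components. Euler's formula gives
\begin{equation}\label{euler}
6\chi(K_0)=\sum_{y\notin\partial K_0}(6-n_y)+\sum_{y\in\partial K_0}(3-n_y).
\end{equation}
Nonexceptional interior nodes of the link contribute at most $0$ to the right-hand side. An exceptional node or a copy of a pole contributes at most $2$, and each free end at most $1$. We show that the right-hand side is at most $4$ while $\chi(K_0)\ge1$, which is a contradiction. Note that a shortest path in $K_0$ is an arc of a great circle between its visits to poles.

\emph{No pole in $K_0$.} All boundary angles are at most $\pi$, so the Gauss--Bonnet formula gives $2\pi\chi(K_0)\ge\operatorname{area}(K_0)>0$. If $z_0\in\Omega$, the right-hand side of \eqref{euler} is at most $2$. Otherwise, consider two nonantipodal points of $K_0$ on the same side of the lune, or on the boundary circle of the hemisphere. A great-circle arc that joins them and avoids the poles stays on that side or circle. So $K_0\cap\partial\Sigma$ has at most two components, and there are at most four free ends.

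\emph{One copy of a pole in $K_0$.} Every point of $K_0$ is joined to this copy by a meridian arc in $K_0$. Hence $\chi(K_0)=1$, and each side of the lune carries at most one free end. The right-hand side is at most $2+1+1$.

\emph{Several copies of poles in $K_0$.} Distinct copies are at distance at least $\pi$ in $K_0$, and a nearest pair $p,p'$ is joined by a meridian. Let $K_1$ be the union of the meridians in $K_0$ from $p$ to $p'$. It is closed. A point of $K_0$ near a nonpolar point of $K_1$ is at distance less than $\pi$ from both $p$ and $p'$. Its shortest paths to them are therefore meridian arcs, so it lies in $K_1$. Since $K_0$ stays connected when the poles are removed, $K_0=K_1$ is a lune. Thus $\chi(K_0)=1$, there are no free ends, and the right-hand side is at most $2+2$.
\end{proof}

\subsection{Restoring the averages}

\begin{lemma}\label{flux}
Let $k\ge5$, and if $k=5$ assume that the mesh resolves the corners. For every $v\in V_h^k$ there is $w\in V_h^k$ such that $\dive w|_T$ vanishes on the edges of $T$ and $\int_T\dive w=\int_T\dive v$ for every $T$, with
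\[
\|\nabla w\|\le C\|h^{-1}v\|.
\]
\end{lemma}

\begin{proof}
Fix a unit normal $n_F$ on each interior face and put $\phi_F=\int_Fv\cdot n_F$. Inverse estimates give $\sum_Fh_F^{-3}\phi_F^2\le C\|h^{-1}v\|^2$. If $k\ge6$, take $w=\sum_F\phi_F\,n_Fb_F^2/\int_Fb_F^2$, where $b_F$ is the cubic face bubble.

Let $k=5$. For $L$ as in \eqref{L}, let $\|L\|_*$ be the norm of $w\mapsto L(\dive w)$ on $V_h^5$ with the norm $\|\nabla w\|$. Let $h_\nu$ be the mesh size at $\nu$. Testing with $w_\nu=R_\nu/h_\nu$ gives $\sum_\nu h_\nu^{-1}|R_\nu|^2\le C\|L\|_*^2$.

Square the estimate of Proposition \ref{key}, multiply by $h_F^3$ and sum over $F$. The patches have bounded overlap, and the elements within each are of comparable size. So for a fixed small $\eta$ the last term can be absorbed, and
\[
\sum_Fh_F^3\delta_F^2\le C\|L\|_*^2 .
\]
Consequently
\[
\Big|\sum_Tc_T\int_T\dive v\Big|\le\sum_F\delta_F|\phi_F|\le C\|h^{-1}v\|\,\|L\|_* .
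\]
By the Hahn--Banach theorem, there is $w\in V_h^5$ with $\|\nabla w\|\le C\|h^{-1}v\|$ such that
\[
L(\dive w)=7\sum_Tc_T\int_T\dive v\qquad\text{for all }c\text{ and }x .
\]
Taking $c=0$ shows that $\dive w$ vanishes on the edges. Taking $x=0$ gives the integrals, because $|T|\sum_\alpha q_{T,\alpha}=35\int_Tq$ for quartic $q$.
\end{proof}

\subsection{The final step}

\begin{theorem}\label{main}
Let $k\ge5$, and if $k=5$ assume that the mesh resolves the corners. Then
\[
\dive V_h^k=Q_h^{k-1}\qquad\text{and}\qquad C^{-1}\sigma_h\le\beta_h^k\le C\sigma_h ,
\]
where $C$ depends only on $\Omega$, $k$ and the shape regularity.
\end{theorem}

\begin{proof}
Let $q\in Q_h^{k-1}$. Take $v_1$ from Proposition \ref{means} and put $q_1=q-\dive v_1$. Then $q_1\in Q_h^{k-1}$ has mean zero on each tetrahedron, and $\|q_1\|\le C\|q\|$.

At each vertex $z$ and for $m=1,2$, choose a preimage $u^m\in H_z^m$ of least norm for the Taylor term of $q_1$ of degree $m-1$. Expand $u^1+u^2$ in Bernstein polynomials of degree $k$, and keep the terms with $\nu_z\ge k-2$. This gives a field in $V_h^k$ supported in $\omega_z$. It has the same derivatives as $u^1+u^2$ up to order two at $z$. Since $k-2\ge3$, its derivatives up to order two vanish at all other vertices. The sum $v_2$ of these fields satisfies
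\[
\|\nabla v_2\|+\|h^{-1}v_2\|\le C\sigma_h^{-1}\|q\| .
\]
The function $q_2=q_1-\dive v_2\in Q_h^{k-1}$ vanishes with its gradient at all vertices.

The only edge indices at which $q_2$ can have nonzero coefficients are therefore $\alpha=z^ay^b$ with $a,b\ge2$. For each such $\alpha$ and $e=zy$, apply Lemma \ref{edge}(b) to $g_i=(q_2)_{T_i,\alpha}$, and form $k^{-1}\sum_ru_rB_{\alpha r}$. By \eqref{divB}, its divergence has the coefficients $g_i$ at $\alpha$ and has no other edge coefficients. By Lemma \ref{edge}(a),
\[
|A_e(g)|\le C\max_i\big(\|q_1\|_{L^\infty(T_i)}+\Theta(e)\|\nabla v_2\|_{L^\infty(T_i)}\big).
\]
The factor $\Theta(e)$ cancels the denominator in Lemma \ref{edge}(b). So the sum $v_3$ of these fields also satisfies $\|\nabla v_3\|+\|h^{-1}v_3\|\le C\sigma_h^{-1}\|q\|$.

Take $w$ from Lemma \ref{flux} for $v_2+v_3$. Then $q_1-\dive(v_2+v_3-w)$ vanishes on all edges and has mean zero on each tetrahedron. By Proposition \ref{bubble}, it is the divergence of a sum $v_4$ of bubbles. The field $v=v_1+v_2+v_3-w+v_4$ satisfies
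\[
\dive v=q,\qquad\|\nabla v\|\le C\sigma_h^{-1}\|q\| .
\]
This proves the first assertion and the lower bound.

For the upper bound we construct pressures from their edge coefficients. In each case we make the mean zero on each tetrahedron by adding a multiple of a Bernstein polynomial with a non-edge index. This changes neither the edge traces nor the gradients at vertices.

Suppose that $\sigma(z)<1$, and take $g\in\dive H_z^m$ for which the constant $\sigma(z)$ is attained. Let $q$ have the coefficients of $g$ at the indices with $\alpha_z\ge k-2$, and no other edge coefficients. By Lemma \ref{edge}(a), $q\in Q_h^{k-1}$, and $\|q\|\le C\|g\|_{L^2(\omega_z)}$. If $\dive v=q$, the Taylor term of $v$ of degree $m$ at $z$ is a preimage of $g$. Hence $\|g\|_{L^2(\omega_z)}\le C\sigma(z)\|\nabla v\|$, and $\beta_h^k\le C\sigma(z)$.

Suppose next that $e=zy$ is nonsingular and $A_e\neq0$. Let $q$ have a single nonzero edge coefficient, equal to $1$, at $z^2y^{k-3}$ on one tetrahedron. Then $q\in Q_h^{k-1}$ and $\|q\|\le Ch_e^{3/2}$. If $\dive v=q$, Lemma \ref{edge}(a) gives $1\le C\Theta(e)h_e^{-3/2}\|\nabla v\|$. Hence $\beta_h^k\le C\Theta(e)$.

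In the remaining cases $\sigma(z)=1$ or $\Theta(e)\ge1/C$, and it suffices that $\beta_h^k\le\sqrt3$.
\end{proof}

The quantity $\sigma_h$ is bounded below on any family with finitely many vertex stars up to similarity. Thus the elements of degree $k\ge5$ are inf-sup stable on the uniform Freudenthal refinements of every tetrahedral mesh. The theorem also shows that, on a mesh that resolves the corners, the divergence is onto the full space of discontinuous mean-zero pressures either for all $k\ge5$ or for none.

Some condition at the corners is needed when $k=5$. Let $\Omega$ consist of two tetrahedra whose common face is degenerate at none of its edges. The choice $c_T\ne c_{T'}$, $m=j/\kappa$, $x=m/2$ in \eqref{M}--\eqref{F} gives a functional that annihilates $\dive V_h^5$ but not $Q_h^4$.

\section{Failure of the inf-sup condition for $k=4$}\label{fail}

\begin{theorem}\label{quartic}
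Let $\Omega=\{\xi\in\mathbb R^3:|\xi_1|+|\xi_2|<\xi_3<1\}$. There are two shape-regular sequences of meshes of $\Omega$, indexed by $N\ge3$, that resolve the corners and have finitely many vertex stars up to similarity, with the following properties.
\begin{enumerate}
\item[(a)] The first has $3N+2$ tetrahedra, and $\beta_h^4\le C\gamma^N$ with $\gamma=16/(27\sqrt3)<0.35$.
\item[(b)] The second has maximal mesh size at most $C/N$, and $\beta_h^4\le C/N$.
\end{enumerate}
On both sequences, $\sigma_h$ and each $\beta_h^k$ with $k\ge5$ are bounded away from zero.
\end{theorem}

The last statement follows from the finiteness of the stars and Theorem \ref{main}. For (a) and (b) we construct approximate spurious modes.

\subsection{The meshes}

Fix $0<\rho<1$. Put $P_n^\pm=\rho^n(\pm1,0,1)$ for even $n$ and $P_n^\pm=\rho^n(0,\pm1,1)$ for odd $n$. Let $e_n=P_n^+P_n^-$. The mesh $\mathcal T_N$ consists of the tetrahedra
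\[
\Phi_n=[e_n,e_{n+1}]\quad(0\le n<N),\qquad
S_n^\pm=[e_n,P_{n-1}^\pm,P_{n+1}^\pm]\quad(0\le n\le N).
\]
In $S_0^\pm$ we replace $P_{-1}^\pm$ by $(0,\pm1,1)$, and in $S_N^\pm$ we replace $P_{N+1}^\pm$ by the origin. All vertices lie on $\partial\Omega$. The interior edges are $e_1,\dots,e_N$; the last has valence three and the others have valence four.

For the second sequence, cut $\Omega$ into two tetrahedra along $\xi_2=0$. Divide each into $N^3$ pieces by the Freudenthal rule, using one numbering of the five vertices. The two pieces at the origin form $N^{-1}\Omega$. Replace them by $N^{-1}\mathcal T_N$, and call the result $\mathcal T_N'$.

For fixed $\rho$, both sequences have finitely many stars up to similarity. No interior edge ends at a corner, and no interior face has three corners as vertices.

\subsection{The equations for symmetric functionals}

Let $k=4$ in \eqref{L}, and now write $x_{T,zy}=x_{T,z^2y}$. Let $F=zyr=T\cap T'$. The five vertices of $T\cup T'$ satisfy one affine relation $\sum a_ii=0$, $\sum a_i=0$. Normalize it so that the vertex $p$ of $T$ opposite $F$ has $a_p=|T'|$. Then $\nabla\lambda_i^T-\nabla\lambda_i^{T'}=(a_i/|T'|)\nabla\lambda_p^T$ for $i\in F$, and $J_F=-|T|(c_T-c_{T'})\nabla\lambda_p^T$. So $R_{z^2yr}=0$ exactly when $x_{T,zy}$ and $x_{T,zr}$ change sign across $F$ and
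\begin{equation}\label{F4}
a_rx_{T,zy}+a_yx_{T,zr}=|T||T'|(c_T-c_{T'}).
\end{equation}

Consider data on $\mathcal T_N$ that alternate in this way and are invariant under the reflections $\xi_1\mapsto-\xi_1$ and $\xi_2\mapsto-\xi_2$. On $\Phi_n$, denote $x_{T,zy}$ by $w_n$ when $zy=e_n$, by $X_n$ when $z\in e_n$ and $y\in e_{n+1}$, and by $Y_n$ when $z\in e_{n+1}$ and $y\in e_n$. By alternation, the coefficient for $e_n$ on $\Phi_{n-1}$ is also $w_n$.

Put $u_n=(1-\rho)\rho^{3n}/3$. For $1\le n<N$ the volumes are
\[
|\Phi_n|=2\rho u_n,\qquad|\Phi_{n-1}|=2\rho^{-2}u_n,\qquad|S_n^\pm|=\frac{1+\rho}{\rho}u_n .
\]
The affine relations for the faces $[e_n,P_{n+1}^+]$ and $[e_n,P_{n-1}^+]$, divided by $u_n$, are
\begin{align*}
\tfrac{1+\rho}{\rho}P_{n+1}^-+2\rho P_{n-1}^+-\tfrac{1-\rho}{\rho}P_{n+1}^+-(1+\rho)(P_n^++P_n^-)&=0,\\
\tfrac{1+\rho}{\rho}P_{n-1}^-+\tfrac2{\rho^2}P_{n+1}^++\tfrac{1-\rho}{\rho}P_{n-1}^+-\tfrac{1+\rho}{\rho^2}(P_n^++P_n^-)&=0 .
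\end{align*}
Write $S_n$ for either of $S_n^\pm$, and set
\[
g_n=\frac{|\Phi_n||S_n|}{u_n}(c_{\Phi_n}-c_{S_n}),\qquad
g_n'=\frac{|\Phi_{n-1}||S_n|}{u_n}(c_{\Phi_{n-1}}-c_{S_n}),\qquad
W_n=\frac{1-\rho}{\rho}w_n .
\]
Then the equations \eqref{F4} become
\begin{align}
g_n&=-W_n-(1+\rho)X_n,& g_n&=-2(1+\rho)Y_n,\label{down}\\
g_n'&=W_n-(1+\rho)\rho^{-2}Y_{n-1},& g_n'&=-2(1+\rho)\rho^{-2}X_{n-1}.\label{up}
\end{align}

Next let $e_n=zy$. By symmetry, $R_{z^2y^2}$ is vertical. The $\xi_3$-derivative of $\rho^n(\lambda_z+\lambda_y)$ is $1/(1-\rho)$ on $\Phi_n$, $-\rho/(1-\rho)$ on $\Phi_{n-1}$, and $1$ on $S_n^\pm$. So the first sum in \eqref{R} has vertical component $-\rho^{-n}w_n$. The second has vertical component $\rho^{1-n}(g_n-\rho g_n')/(1-\rho^2)$. Thus $R_{z^2y^2}=0$ is equivalent to
\begin{equation}\label{mid}
g_n-\rho g_n'=(1+\rho)W_n .
\end{equation}

The equation $R_{z^3y}=0$ imposes no restriction. The gradients of $\lambda_y$ on the tetrahedra around $e_n$ span $\mathbb R^3$, so it can be solved for the coefficients $x_{T,z^3}$. These occur in no other residual, because $z\in\partial\Omega$ and $e_n$ is the only interior edge at $z$.

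Eliminate $X_n$ and $Y_n$, and try $(g_n,g_n',W_n)=s^n(g,g',W)$. With $\tau=\rho^2s$, equations \eqref{down}--\eqref{mid} reduce to
\[
g'-W=\frac g{2\tau},\qquad g+W=\frac{\tau g'}2,\qquad g-\rho g'=(1+\rho)W .
\]
This system has a nonzero solution exactly when
\begin{equation}\label{char}
2\tau^2-7(1+\rho)\tau+2\rho=0,
\end{equation}
and every nonzero solution has $g\ne0$. We use two choices.
\begin{enumerate}
\item[(a)] Take $\rho=3/4$ and $\tau=1/8$. Then $s=2/9$, $(g,g',W)=(5,16,-4)$, and $s\rho^{-3/2}=\gamma$.
\item[(b)] With $\tau=\rho^{7/2}$, the left-hand side of \eqref{char} is positive at $\rho=1/2$ and negative at $\rho=3/4$. Take for $\rho$ a zero in between. Then $s\rho^{-3/2}=1$.
\end{enumerate}

\subsection{Proof of Theorem \ref{quartic}}

For $1\le n<N$, let $q_n$ be the piecewise cubic whose coefficients at the non-edge indices are $1$ on $\Phi_n$ and $-|\Phi_n|/(2|S_n|)$ on $S_n^\pm$, all other coefficients being zero. For symmetric data,
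\begin{equation}\label{qn}
L(q_n)=\frac{\rho}{1+\rho}\,g_n,\qquad\|q_n\|\le C\rho^{3n/2}.
\end{equation}

We first show that $q_n\in\dive V_h^4$ on $\mathcal T_N$. It suffices to prove $L(q_n)=0$ for every $L$ that annihilates $\dive V_h^4$. Averaging over the reflections, we may assume that $L$ is symmetric.

Since $e_N=zy$ has odd valence, the coefficients $x_{T,zy}$ and $x_{T,yz}$ vanish. The vertical component of $R_{z^2y^2}=0$ then gives $c_{\Phi_{N-1}}=c_{S_N}$. For the face $[e_N,P_{N-1}^+]$, the affine relation is a multiple of
\[
P_{N-1}^++P_{N-1}^--\rho^{-1}(P_N^++P_N^-)+(2\rho^{-1}-2)\,\mathbf 0=0,
\]
where $\mathbf 0$ is the apex. So \eqref{F4} gives $X_{N-1}=Y_{N-1}=0$. Whenever $X_n=Y_n=0$ with $n\ge1$, equations \eqref{down}, \eqref{mid} and \eqref{up} give in turn $g_n=W_n=0$, $g_n'=0$, and $X_{n-1}=Y_{n-1}=0$. Hence $g_n=0$ for $1\le n<N$, as required.

Now take the solution found above and multiply $g_n,g_n',w_n,X_n,Y_n$ by weights $\chi_n$ with $\chi_N=0$. These numbers determine $c$, up to a constant, through its jumps. Choose the $x_{T,z^3}$ so that $R_{z^3y}=0$ on the interior edges, and set all remaining coefficients to zero.

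Equations \eqref{down} and \eqref{mid} still hold for $1\le n<N$, and the residuals on $e_N$ and on the face $[e_N,\mathbf 0]$ vanish. On the faces $[e_n,P_{n-1}^\pm]$, $1\le n\le N$, the residuals are at most $C|\chi_n-\chi_{n-1}|s^n\rho^{-n}$. Each $v\in V_h^4$ vanishes on a face of $S_n^\pm$, so its coefficients there are at most $C\rho^{-n/2}\|\nabla v\|_{L^2(S_n^\pm)}$. Provided that the residuals on the faces $[e_0,P_1^\pm]$ vanish, we obtain
\begin{equation}\label{res}
|L(\dive v)|\le C\sum_{n=1}^N|\chi_n-\chi_{n-1}|\,(s\rho^{-3/2})^n\,\|\nabla v\|_{L^2(S_n^+\cup S_n^-)} .
\end{equation}

For (a), take $\chi_n=1$ for $n<N$. The affine relation for the face $[e_0,P_1^+]$ is a multiple of
\[
P_1^-+2\rho\,(0,1,1)-P_1^+-\rho(P_0^++P_0^-)=0 .
\]
We redefine $c_{S_0}$ so that \eqref{F4} holds at $P_1^+$. Since the coefficient of $P_1^+$ is nonzero, we can then redefine $w_0$ so that \eqref{F4} holds at $P_0^\pm$. No other residual changes, because $e_0\subset\partial\Omega$. If $\dive v=q_1$, then \eqref{qn} and \eqref{res} give $1\le C\gamma^N\|\nabla v\|$. Since $\|q_1\|\le C$, this proves (a).

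For (b), dilate $\mathcal T_N'$ by the factor $N$. This does not change $\beta_h^4$, and the dilated mesh contains $\mathcal T_N$. Take $\chi_n=\min(n,N-n)/N$. Since $\chi_0=0$, we can extend the data outside $\mathcal T_N$ by $x=0$ and $c=c_{S_0}=c_{\Phi_0}$ without creating further residuals. By \eqref{res} and the Cauchy--Schwarz inequality,
\[
|L(\dive v)|\le CN^{-1/2}\|\nabla v\| .
\]
The function $q=\sum_{n=1}^{N-1}\rho^{-3n/2}q_n$ lies in $\dive V_h^4$, since preimages on $\mathcal T_N$ extend by zero. By \eqref{qn}, $\|q\|\le CN^{1/2}$ and $|L(q)|\ge C^{-1}\sum_n\chi_n\ge N/C$. So every preimage $v$ of $q$ satisfies
\[
\|\nabla v\|\ge N^{3/2}/C\ge N\|q\|/C .
\]
This proves (b). \qed

\section{Appendix: Proof of Lemma \ref{edge}}

Let $\tau$ be a unit tangent of $e$. For each face spanned by $e$ and a vertex $r$, let $\tau_r$ be the vector from the line of $e$ to $r$ that is perpendicular to $e$. At a point of $e$,
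\[
\dive v|_{T_i}=\tau\cdot\partial_\tau v+\sum_{r}(\partial_{\tau_r}v)\cdot\nabla\lambda_r^{T_i}.
\]
The derivatives $\partial_\tau v$ and $\partial_{\tau_r}v$ are tangential, so they are single valued and vanish on boundary faces. The first term therefore cancels in $A_e$. By \eqref{kappa}, what remains is a sum over the interior faces of terms $\pm\kappa_{F,e}\,n_T\cdot\partial_{\tau_r}v$. Since $|\kappa_{F,e}|\le C\Theta(e)/h_e$ and $|\tau_r|\le Ch_e$, this proves (a).

For (b), the choice $u_r=b_r\tau_r$ contributes $b_r$ on each of the two tetrahedra that share the face through $r$. Successive elimination around $e$ shows that such choices produce every $g$ with $A_e(g)=0$, with $|b_r|\le C\max_i|g_i|$. This includes every $g$ if $e$ is interior and of odd valence.

If $A_e(g)\neq0$, first choose a face at which $\Theta(e)$ is attained. By \eqref{kappa}, a multiple $u_r$ of its normal with $|u_r|\le Ch_e|A_e(g)|/\Theta(e)$ produces data with the same alternating sum as $g$. Subtract these data from $g$ and apply the previous case. \qed

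\end{document}
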